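\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\qlb}{\mathrm{QLB}}
\newcommand{\lb}{\mathrm{LB}}
\newcommand{\itlb}{\mathrm{ITLB}}
\newcommand{\sort}{\textsc{Sort}}
\newcommand{\Exp}[1]{\mathbf{E}_{\sigma}\left[#1\right]}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{A short proof of the information-theoretic\\ lower bound for quantum sorting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the number of quantum comparisons needed to find an unknown linear extension of a known poset $P$.
Cardinal, Joret, and Roland showed that when $P$ is series-parallel, this number is at least a constant times the logarithm of the number of linear extensions.
We give a short proof, in which their analysis of polytopes, order statistics, and poset compositions is replaced by one telescoping product.
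The proof applies to every poset, and so it also establishes a conjecture of Yao (STOC'04).
\end{abstract}

\section{Introduction}

In \emph{sorting under partial information}, denoted $\sort_P$, an algorithm knows a poset $P$ on $n$ elements and must determine a hidden linear extension of $P$ by comparing pairs of elements.
Write $\Delta(P)$ for the set of linear extensions.
A classical algorithm needs $\log_2|\Delta(P)|$ comparisons in the worst case, since each one returns a single bit.
The problem goes back to Fredman~\cite{F76}, and Kahn and Saks~\cite{KS84} showed that $O(\log|\Delta(P)|)$ comparisons always suffice.

Counting bits does not give the same lower bound when comparisons are made in superposition.
Nevertheless, H\o yer, Neerbek, and Shi~\cite{HNS02} showed that the bound remains true, up to a constant factor, for ordinary sorting and for ordered search.
For arbitrary $P$, Yao~\cite{Y04} obtained the quantum lower bound $c\log|\Delta(P)|-c'n$, with absolute constants $c,c'>0$, and conjectured that the linear term can be dropped.
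Cardinal, Joret, and Roland confirmed this for \emph{series-parallel} posets, those built from singletons by disjoint unions and ordinal sums.

\begin{theorem}[Cardinal, Joret, and Roland~\cite{CJR19}]
\label{thm:cjr}
There is a constant $c>0$ such that, for every series-parallel poset $P$, any bounded-error quantum algorithm for $\sort_P$ makes at least $c\log|\Delta(P)|$ comparisons.
\end{theorem}

Theirs is the only earlier proof we know of.
It starts from an adversary bound, rewrites it as an integral over the order polytope using order statistics, and carries this integral to the chain polytope using a theorem of Stanley~\cite{S86}.
It then follows the integral through the compositions that build $P$, with the help of Stirling's formula.

We start from essentially the same adversary bound and replace all the later steps by one elementary inequality, Lemma~\ref{lem:kraft}.
This inequality needs no assumption on $P$, so we obtain Theorem~\ref{thm:cjr} as a special case of Yao's conjecture.
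Let $Q_\varepsilon$ denote quantum query complexity with error probability at most $\varepsilon$ on every input.

\begin{theorem}
\label{thm:main}
For every finite poset $P$ and every $0\leq\varepsilon<1/2$,
$$
Q_\varepsilon(\sort_P)\geq \frac{1-2\sqrt{\varepsilon(1-\varepsilon)}}{4\pi}\,\ln|\Delta(P)|.
$$
\end{theorem}

The proof quotes two standard results, both also used in~\cite{CJR19}: the spectral adversary theorem and Hilbert's inequality.
Section~\ref{sec:gaps} defines the gaps of a linear extension.
Section~\ref{sec:quantum} bounds the query complexity in terms of these gaps, following the earlier papers with a shorter norm computation.
The new argument is in Section~\ref{sec:proof}.

\section{Sorting and gaps in linear extensions}
\label{sec:gaps}

Let $P$ be a poset on $[n]=\{1,\dots,n\}$.
We call $j$ a \emph{predecessor} of $i$ if $j<_P i$.
A linear extension is a bijection $\sigma:[n]\to[n]$ with $\sigma(j)<\sigma(i)$ whenever $j<_P i$, and $\sigma(i)$ is the \emph{rank} of $i$.
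We write $\mathbf{E}_\sigma$ for the expectation over a uniformly random $\sigma\in\Delta(P)$.

\paragraph*{Gaps.}
The \emph{gap} of $i$ in $\sigma\in\Delta(P)$ is the distance from $i$ to its last predecessor:
$$
d_i(\sigma)\coloneqq\sigma(i)-\max\{\sigma(j): j<_P i\},
$$
where $\max\emptyset=0$.
This positive integer is the $i$th coordinate of Stanley's transfer map~\cite{S86} applied to the ranks, although we use no property of that map.
Observe that moving $i$ down by $k\geq1$ positions, while keeping the other elements in the same order, produces a linear extension if and only if $k\leq d_i(\sigma)-1$.

\paragraph*{Two lower bounds.}
Let $H_q=\sum_{k=1}^q 1/k$, with $H_0=0$.
In the notation of~\cite{CJR19}, the quantities to be compared are
$$
\itlb(P)\coloneqq\ln|\Delta(P)|
\qquad\text{and}\qquad
\qlb(P)\coloneqq\Exp{\sum_{i\in[n]}H_{d_i(\sigma)-1}}.
$$

\section{Quantum sorting and the adversary method}
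\label{sec:quantum}

\paragraph*{Two standard tools.}
Let $\Gamma$ be a matrix with rows and columns indexed by $\Delta(P)$.
For distinct $i,j\in[n]$, let $\Gamma^{ij}$ be obtained from $\Gamma$ by keeping the entries $(\sigma,\tau)$ for which $\sigma$ and $\tau$ order $i$ and $j$ differently, and setting all other entries to zero.
For $\sort_P$, the spectral adversary theorem reads as follows; see also~\cite[Theorem~1]{HLS07}.

\begin{theorem}[Barnum, Saks, and Szegedy~\cite{BSS03}]
\label{thm:adv}
If $\Gamma\neq0$ is symmetric, with nonnegative entries and zero diagonal, then for $0\leq\varepsilon<1/2$,
$$
Q_\varepsilon(\sort_P)\geq\frac{1-2\sqrt{\varepsilon(1-\varepsilon)}}{2}\cdot
\frac{\norm{\Gamma}}{\max_{i\neq j}\norm{\Gamma^{ij}}},
$$
where $\norm{\cdot}$ is the spectral norm.
\end{theorem}

We also use \emph{Hilbert's inequality} (see~\cite{C83}): every finite submatrix of the Hilbert matrix $\bigl(1/(k+l-1)\bigr)_{k,l\geq1}$ has spectral norm at most $\pi$.

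\paragraph*{The matrix.}
Write $\sigma\sim_i\tau$ if $\sigma,\tau\in\Delta(P)$ induce the same order on $[n]\setminus\{i\}$.
This is an equivalence relation, and distinct members of a class give distinct ranks to $i$.
Define
$$
\Gamma\coloneqq\sum_{i\in[n]}\Gamma_i,
\qquad
(\Gamma_i)_{\sigma\tau}\coloneqq
\begin{cases}
1/|\sigma(i)-\tau(i)| & \text{if }\sigma\sim_i\tau\text{ and }\sigma\neq\tau,\\
0 & \text{otherwise.}
\end{cases}
$$
These weights are due to H\o yer, Neerbek, and Shi~\cite{HNS02}, and were applied to posets by Yao~\cite{Y04}.
The matrix is that of~\cite{CJR19}, except that a swap of adjacent elements is counted once for each of the two elements.
The next two lemmas correspond to Lemmas~1 and~2 of that paper.

\begin{lemma}
\label{lem:num}
$\norm{\Gamma}\geq 2\,\qlb(P)$.
\end{lemma}
\begin{proof}
By the observation in Section~\ref{sec:gaps}, the entries $(\Gamma_i)_{\sigma\tau}$ with $\sigma$ fixed and $\tau(i)<\sigma(i)$ add up to $H_{d_i(\sigma)-1}$.
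By symmetry, all the entries of $\Gamma_i$ add up to $2\sum_\sigma H_{d_i(\sigma)-1}$.
Testing $\Gamma$ on the all-ones vector gives
$\norm{\Gamma}\geq \mathbf{1}^T\Gamma\mathbf{1}/|\Delta(P)|=2\,\qlb(P)$.
\end{proof}

\begin{lemma}
\label{lem:den}
$\norm{\Gamma^{ij}}\leq2\pi$ for all $i\neq j$.
\end{lemma}
\begin{proof}
Moving a third element does not change the order of $i$ and $j$, so $\Gamma^{ij}=\Gamma_i^{ij}+\Gamma_j^{ij}$.
By symmetry, it suffices to show that $\lVert\Gamma_i^{ij}\rVert\leq\pi$.

This matrix is block diagonal, with one block for each class of $\sim_i$.
Fix a class, and let $r$ be the rank of $j$ in the order that its members induce on $[n]\setminus\{i\}$.
Members with $i$ before $j$ give $i$ a rank $r+1-k$ with $k\geq1$.
Members with $i$ after $j$ give $i$ a rank $r+l$ with $l\geq1$.
The entry joining two such members is $1/(k+l-1)$.
Hence the block has the form $\left(\begin{smallmatrix}0&B\\B^T&0\end{smallmatrix}\right)$, where $B$ is a possibly empty submatrix of the Hilbert matrix, and its norm is $\norm{B}\leq\pi$.
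\end{proof}

\section{A proof of Yao's conjecture for all posets}
\label{sec:proof}

It remains to show that a poset with many linear extensions has large gaps on average.
This follows from an inequality of Kraft type.

\begin{lemma}
\label{lem:kraft}
For every poset $P$ on $[n]$,
$$
\sum_{\sigma\in\Delta(P)}\ \prod_{i\in[n]}\frac{1}{d_i(\sigma)^2}\leq1.
$$
\end{lemma}
\begin{proof}
We describe a random process that outputs each $\sigma\in\Delta(P)$ with probability at least $\prod_i d_i(\sigma)^{-2}$.

Assign the ranks $1,\dots,n$ in turn, one per step.
An element is \emph{available} if it has no rank yet but all its predecessors do.
Its \emph{age} is the number of steps at which it has been available, including the current one.
At each step, give the next rank to an available element, chosen with probability inversely proportional to its age.

Consider a step at which the set of available elements is $S$, with ages $a_j\geq1$.
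For every $i\in S$,
$$
\sum_{j\in S}\frac1{a_j}
\ \leq\ 1+\sum_{j\in S\setminus\{i\}}\frac1{a_j}
\ \leq\ \prod_{j\in S\setminus\{i\}}\left(1+\frac1{a_j}\right).
$$
Given the previous choices, the probability of choosing $i$ is therefore
\begin{equation}
\label{eqn:step}
\frac{1/a_i}{\sum_{j\in S}1/a_j}
\ \geq\ \frac1{a_i}\prod_{j\in S\setminus\{i\}}\frac{a_j}{a_j+1}.
\end{equation}
On the right-hand side, an available element of age $a$ contributes a factor $1/a$ if it is chosen, and $a/(a+1)$ if it is passed over.

Now fix $\sigma\in\Delta(P)$, and multiply~\eqref{eqn:step} over the $n$ steps of the run that outputs $\sigma$.
In this run, an element $i$ with gap $d=d_i(\sigma)$ is available exactly at steps $\sigma(i)-d+1,\dots,\sigma(i)$.
It is passed over at ages $1,\dots,d-1$ and chosen at age $d$, so its total contribution is
$$
\left(\prod_{a=1}^{d-1}\frac{a}{a+1}\right)\cdot\frac1d=\frac1{d^2}.
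$$
Thus $\sigma$ is output with probability at least $\prod_i d_i(\sigma)^{-2}$.
The output probabilities add up to $1$, which proves the lemma.
\end{proof}

\begin{lemma}
\label{lem:main}
For every poset $P$ on $[n]$, we have $2\,\qlb(P)\geq\itlb(P)$.
\end{lemma}
\begin{proof}
Using $H_{d-1}\geq\ln d$, then the convexity of $-\ln$, then Lemma~\ref{lem:kraft}, we get
\[
2\,\qlb(P)
\geq\Exp{-\ln\prod_{i}d_i(\sigma)^{-2}}
\geq-\ln\Exp{\prod_{i}d_i(\sigma)^{-2}}
\geq\ln|\Delta(P)|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The statement is trivial if $|\Delta(P)|=1$.
Otherwise, Lemmas~\ref{lem:num} and~\ref{lem:main} give $\norm{\Gamma}\geq\ln|\Delta(P)|>0$, and Lemma~\ref{lem:den} gives $\max_{i\neq j}\norm{\Gamma^{ij}}\leq2\pi$.
The matrix $\Gamma$ is symmetric and nonnegative, with zero diagonal, so Theorem~\ref{thm:adv} yields the bound.
\end{proof}

\paragraph*{Discussion.}
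Bounding the size of a set by exhibiting a probability distribution on it is the usual source coding argument.
Generating a linear extension by biased choices among the available elements is familiar from sequential importance sampling; see Beichl and Jensen~\cite{BJ19}.
The time an element spends available also governs the cost of the topological heapsort of Haeupler et al.~\cite{HHIRTT24}.
Classical algorithms of this kind rely on estimates opposite to ours, which bound a sum of logarithms of gaps from above; see van der Hoog, Rotenberg, and Rutschmann~\cite[Lemma~3]{HRR25}.
To our knowledge, the inverse-age rule and Lemma~\ref{lem:kraft} are new.
The lemma avoids a loss linear in $n$ because an element with gap $1$ contributes a factor of exactly $1$.

\section*{Conclusion}

Together with the upper bound of Kahn and Saks~\cite{KS84}, Theorem~\ref{thm:main} shows that the classical and quantum query complexities of $\sort_P$ are both $\Theta(\log|\Delta(P)|)$, with constants independent of $P$.

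The argument also settles the closing conjecture of~\cite{CJR19}, that $\qlb(P)$ is always within a constant factor of the entropy bound $\lb(P)$ of Kahn and Kim.
Indeed, Lemma~\ref{lem:main}, the results of Section~\ref{sec:quantum} with $\varepsilon=0$, and the classical upper bound give
$$
\tfrac12\,\itlb(P)\leq\qlb(P)\leq2\pi\,Q_0(\sort_P)=O(\itlb(P)),
$$
and Kahn and Kim~\cite{KK95} proved that $\lb(P)=\Theta(\itlb(P))$.

\end{document}
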